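\documentclass[12pt]{amsart}
\usepackage{amssymb}
\title[Dense exact subalgebras]{Dense Exact Subalgebras of Weakly Exact von Neumann Algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\varphi}
\newcommand{\B}{{\mathbb B}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\K}{{\mathbb K}}
\newcommand{\M}{{\mathbb M}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\bb}{{\mathcal B}}
\newcommand{\ff}{{\mathcal F}}
\newcommand{\hh}{{\mathcal H}}
\newcommand{\kk}{{\mathcal K}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\diag}{\operatorname{diag}}

\begin{document}
\begin{abstract}
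Kirchberg proved that a von Neumann algebra generated by an exact
$C^*$-algebra is weakly exact. We prove the converse for von Neumann
algebras with separable predual, which answers a question of Ozawa.
In the absence of a finite type I summand, the exact $C^*$-algebra can
be chosen simple. The converse remains true for preduals of density
character $\aleph_1$, and this bound is optimal. We construct a
hyperfinite $\mathrm{II}_1$ factor of density character $\aleph_2$
which has no weakly dense exact, or even locally reflexive,
$C^*$-subalgebra, and which is not a normal retract of the bidual of any
exact operator system.
\end{abstract}
\maketitle

\section{Introduction}
Weak exactness is Kirchberg's adaptation \cite{kicm} of the notion of an
exact $C^*$-algebra to von Neumann algebras. The book \cite{bo} treats
both notions. The purpose of this paper is to decide whether the weakly
exact von Neumann algebras are just the weak closures of exact
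$C^*$-algebras.

Our $C^*$-algebras, subalgebras and $*$-homomorphisms are unital, except
where ideals and cones are involved. The abbreviations ``u.c.p.'',
``c.c.p.'' and ``c.c.'' mean unital completely positive, contractive
completely positive and completely contractive.

\begin{defn}[Kirchberg]
A von Neumann algebra $M$ is \emph{weakly exact} if the following holds
for every closed ideal $J$ of every $C^*$-algebra $B$. Whenever a
representation of $M\otimes_{\min}B$ is normal on $M$ and vanishes on
$M\otimes J$, it factors through $M\otimes_{\min}(B/J)$.
\end{defn}

Kirchberg \cite{kicm} showed that $M$ is weakly exact as soon as it has
a weakly dense exact $C^*$-subalgebra. Ozawa
\cite[Theorem 2 and the remark after it]{ozawa} showed that weak
exactness of an arbitrary $M$ is equivalent to the following local
property.
\begin{itemize}
\item[(L)] For each finite dimensional operator system $E\subset M$, the
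inclusion $E\to M$ is a point-ultrastrong limit of compositions of
u.c.p.\ maps $\p\colon E\to\M_n$ and $\psi\colon\p(E)\to M$.
\end{itemize}
He also showed that condition (\ref{c4}) below always implies weak
exactness, and is equivalent to it when the predual is separable. He
asked whether (\ref{c4}) can then be strengthened to (\ref{c3}).

Later work has relied on substitutes for a dense exact subalgebra. Isono
\cite{isono} introduced weak exactness of a dense $C^*$-subalgebra
relative to $M$, and Ding and Peterson \cite[Theorem 5.1]{dp}
characterized it by nuclearity of the inclusion into $\B(\hh)$ in a
topology weaker than the norm topology. These characterizations led to
permanence of weak exactness under increasing unions, crossed products
by exact groups and amalgamated free products
\cite{isono}\cite{dp}\cite{toyosawa}. They do not produce an exact
subalgebra, and to our knowledge Ozawa's question has remained open.
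We answer it affirmatively.

\begin{thm}\label{main}
Let $M$ be a von Neumann algebra whose predual has density character at
most $\aleph_1$. The following conditions are equivalent.
\begin{enumerate}
\item\label{c1} $M$ is weakly exact.
\item\label{c2} $M$ has a weakly dense exact $C^*$-subalgebra.
\item\label{c3} For some exact $C^*$-algebra $A$, there is a normal
$*$-homomorphism $A^{**}\to M$ with a normal u.c.p.\ right inverse.
\item\label{c4} For some exact operator system $S$, there is a normal
u.c.p.\ map $S^{**}\to M$ with a normal u.c.p.\ right inverse.
\end{enumerate}
If the predual is separable, the subalgebra in \textup{(\ref{c2})} can be
chosen to be separable and to contain any given separable exact
$C^*$-subalgebra of $M$.
\end{thm}

As in \cite{ozawa}, exactness of an operator system $S$ is meant with
constant one. By \cite{kirchberg}\cite{pisierex}, this says that for every
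finite dimensional $E\subset S$ and every $\e>0$ there is an injective
c.c.\ map $\alpha\colon E\to\M_n$ with
$\|\alpha^{-1}|_{\alpha(E)}\|_{\cb}\le1+\e$.

In the separable case we can also make the subalgebra simple.

\begin{thm}\label{simple}
Let $M$ be a weakly exact von Neumann algebra with separable predual and
with no nonzero finite type \textup{I} direct summand. Then $M$ has a
weakly dense separable simple exact $C^*$-subalgebra.
\end{thm}

The restriction on the type is necessary unless $M$ is a matrix algebra,
since a simple unital subalgebra of an algebra with a type $\mathrm{I}_n$
summand has a finite dimensional representation. In particular, a factor
with separable predual is weakly exact if and only if it is generated by
a simple exact $C^*$-algebra.

It is natural to expect that the hypothesis on the predual in
Theorem~\ref{main} can be removed. In fact it cannot be weakened to any
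larger cardinal, even for Ozawa's implication
(\ref{c1})$\Rightarrow$(\ref{c4}). We call a $\mathrm{II}_1$ factor
\emph{hyperfinite} if each of its finite subsets can be approximated in
$\|\cdot\|_2$ from a finite dimensional subalgebra. The conditional
expectations onto these subalgebras verify (L), so such a factor is weakly
exact.

\begin{thm}\label{example}
There is a hyperfinite $\mathrm{II}_1$ factor, with predual of density
character $\aleph_2$, which satisfies none of the conditions
\textup{(\ref{c2})}, \textup{(\ref{c3})}, \textup{(\ref{c4})}. Moreover,
it has no weakly dense locally reflexive $C^*$-subalgebra.
\end{thm}

No set theoretic axioms beyond ZFC are used.

For Theorem~\ref{main}, we cut down an element by an almost central
positive contraction which is strongly close to $1$. This turns the
strong approximation in (L) into a norm approximation. We apply the
operation to paths rather than to single elements, because the new path
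is then a completely positive image of the old one, and earlier estimates
survive when the operation is repeated.

Several ingredients are borrowed. Quasicentral approximate units were
combined with homotopies by Voiculescu \cite{voiculescu}, and were applied
to the ideal of tracially null sequences by Kirchberg and R{\o}rdam
\cite{kr}. A cut-down to norm estimates, without almost centrality,
appears in \cite[Section 3]{dp}. Proposition~\ref{limit} is a variant of
the inductive limit argument of \cite{ozawa}, in the spirit of \cite{bk}.
The use of matrix models in small corners to obtain simplicity follows
Dadarlat \cite{dadarlat} and Brown \cite{brown}. The proof of
Theorem~\ref{example} uses Pisier's multiplicative domain argument
\cite{pisiersimple} and the counting argument behind Kuratowski's free
set theorem.

\section{Proofs}
We call a map \emph{factorable} if it is a composition of two c.c.p.\ maps
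through a finite dimensional $C^*$-algebra, and \emph{nuclear} if it is a
point-norm limit of factorable maps. By Arveson's theorem, a factorable
map extends, with the same target, to any $C^*$-algebra containing its
domain. We use the following known results, which do not require units.
\begin{itemize}
\item (Kirchberg, Wassermann; see \cite[Chapters 3, 9 and 10]{bo}.) A
$C^*$-algebra is exact if and only if it has a nuclear embedding into
some $C^*$-algebra, and then each of its embeddings into $\B(\hh)$ is
nuclear. Exactness passes to subalgebras, quotients and closures of
increasing unions.
\item (Voiculescu \cite{voiculescu}; see \cite[Chapter 7]{bo}.) Cones
$C_0((0,1],D)$, their unitizations and the subalgebras of these are
quasidiagonal. If a separable quasidiagonal $C^*$-algebra acts faithfully
on a separable Hilbert space and contains no nonzero compact operator,
then there is a sequence of finite rank projections which increases to
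$1$ and asymptotically commutes with it in norm.
\end{itemize}

We start with a criterion for exactness.

\begin{prop}\label{limit}
Let $P$ and $B$ be $C^*$-algebras with $P$ separable, let
$\rho_n\colon P\to B$ be $*$-homomorphisms, and let $T_n\colon B\to B$ be
factorable maps. Suppose that
\[
\sum_n\|T_n\rho_n(z)-\rho_{n+1}(z)\|<\infty
\]
for all $z$ in a dense $*$-subalgebra $P_0\subset P$. If $\pi$ is a
representation of $P$ with $\|\pi(z)\|\le\limsup_n\|\rho_n(z)\|$ for
$z\in P_0$, then $\pi(P)$ is exact.
\end{prop}

\begin{proof}
A tilde will denote tensoring with $C_0((0,1])$ or with its identity map.
The map $\tilde T_n$ is nuclear, and $D_n=\tilde\rho_n(\tilde P)$ is a
separable cone.

We claim that on any finite subset of $D_n$, and to within any tolerance,
$\tilde T_n$ is approximated by a composition of c.c.p.\ maps
$\p\colon\tilde B\to\M_r$ and $\psi\colon\M_r\to\tilde B$ in which $\p$ is
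approximately multiplicative. First approximate $\tilde T_n|_{D_n}$ by
$\beta\alpha$, where $\alpha\colon D_n\to\M_d$ and
$\beta\colon\M_d\to\tilde B$ are c.c.p. Write
$\alpha=V^*\sigma(\cdot)V$, where $\sigma$ is a representation on a
separable space $\kk$ and $V\colon\C^d\to\kk$ is a contraction. After adding a
summand, $\sigma$ is faithful and its range contains no nonzero compact
operator. Choose a finite rank projection $q$ which almost commutes with
the image of the finite set and for which $\|qV-V\|$ is small. Let $\p$ be
a c.c.p.\ extension of $q\sigma(\cdot)q\colon D_n\to\B(q\kk)$ to
$\tilde B$, and let $\psi=\beta(V^*\cdot V)$. This proves the claim.

Take self-adjoint $a_1,a_2,\ldots\in P_0$ such that the elements $p(a)$ are
dense in $P$, where $p$ ranges over the noncommutative polynomials without
constant term. Define $z_j\in\tilde P$ by $z_j(t)=ta_j$. By the claim,
there are c.c.p.\ maps $\p_n\colon\tilde B\to\M_{r(n)}$ and
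$\psi_n\colon\M_{r(n)}\to\tilde B$ such that, with
$y_n=(\p_n\tilde\rho_n(z_j))_j$,
\[
\|\p_n\tilde\rho_n(p(z))-p(y_n)\|<2^{-n},\qquad
\|(\psi_n\p_n-\tilde T_n)\tilde\rho_n(p(z))\|<2^{-n}
\]
for the monomials $p$ of degree between $1$ and $n$ in the first $n$
variables. Put $\gamma_n=\p_{n+1}\psi_n$. Each $p(z)$ lies in the
algebraic tensor product of $C_0((0,1])$ and $P_0$. The hypothesis
therefore gives, for every $p$,
\begin{gather}
\sum_n\|\psi_n(p(y_n))-\tilde\rho_{n+1}(p(z))\|<\infty,\tag{i}\\
\sum_n\|\gamma_n(p(y_n))-p(y_{n+1})\|<\infty.\tag{ii}
\end{gather}
Let $D\subset\prod_n\M_{r(n)}$ be the closure of the set of sequences
$(p(y_n))_n$. It is a possibly non-unital $C^*$-algebra. By (ii), the
factorable maps
\[
(c_l)_l\mapsto
(c_1,\ldots,c_n,\gamma_n(c_n),\gamma_{n+1}\gamma_n(c_n),\ldots)
\]
converge on $D$ to the inclusion in the point-norm topology. Hence $D$ is
exact. By (i),
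\[
\|\pi(p(a))\|\le\limsup_n\|\tilde\rho_n(p(z))\|\le\sup_n\|p(y_n)\|.
\]
Thus $\pi(P)$ is a quotient of $D$, and is exact.
\end{proof}

Until the proof of Theorem~\ref{main}, $M\subset\B(\hh)$ is a weakly exact
von Neumann algebra with a faithful normal state $\mu$. Put
\[
|x|=\mu\bigl((x^*x+xx^*)/2\bigr)^{1/2}\le\|x\|.
\]
On a closed ball of $M$, this norm is complete and induces the strong$^*$
topology. By (L) and Arveson's theorem, for each finite $F\subset M$ there
is a sequence of factorable maps $\theta_i\colon M\to\B(\hh)$ with
\begin{equation}
\theta_i(x)\in M\quad\text{and}\quad|\theta_i(x)-x|\to0
\qquad(x\in F).\tag{$*$}
\end{equation}

\begin{lem}\label{cut}
Let $F\subset M$ be finite, and let finitely many bounded sequences
$(z_i)_i$ in $M$ with $|z_i|\to0$ be given. After passing to a common
subsequence, there are positive contractions $k_i\in M$ such that
\[
|1-k_i|\to0,\qquad\|[k_i,x]\|\to0,\qquad\|k_iz_i\|\to0
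\]
for each $x\in F$ and each of the given sequences.
\end{lem}

\begin{proof}
The bounded sequences tending to zero $*$-strongly form a non-unital
$C^*$-subalgebra $\mathcal J\subset\ell_\infty(M)$, which is stable under
left and right multiplication by constant sequences. So $\mathcal J$ is
an ideal of $M+\mathcal J$ and has a quasicentral approximate unit
\cite{arveson}. For each $l$, take a positive contraction
$h^{(l)}\in\mathcal J$ with $\|[h^{(l)},x]\|<1/l$ for $x\in F$ and
$\|(1-h^{(l)})z\|<1/l$ for the given sequences $z$. Choose
$i(l)>i(l-1)$ with $|h^{(l)}_{i(l)}|<1/l$, and put
$k_{i(l)}=1-h^{(l)}_{i(l)}$.
\end{proof}

Let $\bb=C([0,1],\B(\hh))$ be the algebra of norm continuous paths. We
identify operators with constant paths. For a $C^*$-subalgebra
$A\subset M$, put
\[
Z(A)=\{f\in C([0,1],M):f(0)\in A\}.
\]
The next proposition is the main step. The projections $e_i$ are needed
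only for Theorem~\ref{simple}, and may otherwise be taken to be zero.

\begin{prop}\label{key}
Let $A\subset M$ be an exact $C^*$-subalgebra, let $C\subset Z(A)$ be a
separable $C^*$-subalgebra, and let $e_i\in M$ be projections with
$|e_i|\to0$. After passing to a subsequence of $(e_i)$, there are u.c.p.\
maps $\Lambda_i$ from $C([0,1],M)$ to itself and factorable maps
$T_i\colon\bb\to\bb$ such that, for all $f,g\in C$,
\begin{itemize}
\item[(a)] $\|\Lambda_i(fg)-\Lambda_i(f)\Lambda_i(g)\|\to0$,
\item[(b)] $\|\Lambda_i(f)-T_i(f)\|\to0$,
\item[(c)] $|\Lambda_i(f)(1)-f(1)|\to0$,
\item[(d)] $\|\Lambda_i(f)-f\|\to0$ if $f$ is constant,
\item[(e)] $\|[\Lambda_i(f),e_i]\|\to0$.
\end{itemize}
Moreover, $\Lambda_i(f)(0)=f(0)$ for every $f\in Z(\C1)$.
\end{prop}

\begin{proof}
Let a finite set $\ff\subset Z(A)$ and $\e>0$ be given. It suffices to
find one pair of maps, with the last property, and an arbitrarily large
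index $i$ for which the five quantities are less than $\e$ on $\ff$. The
polynomials $f(s)=\sum_ds^dx_d$ with $x_0\in A$ and $x_d\in M$ are dense in
$Z(A)$. As the maps are to be contractive, we may assume that $\ff$
consists of such polynomials.

Let $F$ be the set of coefficients of the members of
$\ff\cup\ff\ff$, and take $\theta_i$ as in $(*)$. Apply Lemma~\ref{cut}
to $F$ and to the sequences $(e_i)$ and $(\theta_i(x)-x)$ for $x\in F$.
For $f(s)=\sum_ds^dx_d$ in $\ff\cup\ff\ff$, put
\[
f^{[i]}(s)=\sum_ds^dk_i^dx_d.
\]
Then (a), (c), (d) and (e) hold on $\ff$ with $f^{[i]}$ in place of
$\Lambda_i(f)$. Indeed, (a) follows from $\|[k_i,x_d]\|\to0$, (c) follows
from $|1-k_i|\to0$, and (d) is trivial. For (e), we have
\[
\|(f^{[i]}-x_0)e_i\|\to0,\qquad\|e_i(f^{[i]}-x_0)\|\to0,
\]
since $\|k_ie_i\|\to0$. This gives (e) provided that $\|[x_0,e_i]\|\to0$.
\emph{We require, as part of the hypothesis on the projections, that they
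commute with $A$.} In both applications this is automatic, as either
$e_i=0$ or $A=\C1$.

To obtain completely positive maps, fix $m\ge1$ and put
\[
b_j(t)=\Bigl(\binom mjt^j(1-t)^{m-j}\Bigr)^{1/2}\qquad(0\le j\le m).
\]
Since $\sum_jb_j^2=1$ on $[0,1]$, the formula
\[
\Lambda_{m,i}(f)(s)=\sum_{j=0}^mb_j(k_i)\,f(js/m)\,b_j(k_i)
\]
defines a u.c.p.\ map on $C([0,1],M)$, and
$\Lambda_{m,i}(f)(0)=f(0)$ if $f(0)$ is a scalar. For
$f\in\ff\cup\ff\ff$ we have $\|[b_j(k_i),x_d]\|\to0$, and hence
\[
\limsup_i\|\Lambda_{m,i}(f)-f^{[i]}\|\le
\sum_d\|x_d\|\max_{0\le t\le1}
\Bigl|\sum_{j=0}^m(j/m)^db_j(t)^2-t^d\Bigr|.
\]
The right hand side tends to zero as $m\to\infty$, by Bernstein's
approximation theorem. So we can fix $m$ such that the quantities in (a),
(c), (d) and (e) for $\Lambda_{m,i}$ are less than $\e$ on $\ff$ for all
large $i$.

Now define $T_i'\colon Z(A)\to\bb$ by
\[
T_i'(f)(s)=b_0(k_i)f(0)b_0(k_i)
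+\sum_{j=1}^mb_j(k_i)\,\theta_i(f(js/m))\,b_j(k_i).
\]
The map $f\mapsto f(0)$ from $Z(A)$ to $\B(\hh)$ is nuclear because $A$ is
exact. The map $\id_{C[0,1]}\otimes\theta_i$ is nuclear as well. Thus
$T_i'$ is a nuclear map into $\bb^{\oplus(m+1)}$ followed by the u.c.p.\
map $(h_j)_j\mapsto\sum_jb_j(k_i)h_jb_j(k_i)$, and so it is nuclear. For
$j\ge1$ we have $b_j(0)=0$, whence
\[
\|b_j(k_i)(\theta_i(x)-x)\|\to0\qquad(x\in F).
\]
It follows that $\|T_i'(f)-\Lambda_{m,i}(f)\|\to0$ for $f\in\ff$. For a
large $i$, approximate $T_i'$ on $\ff$ by a factorable map and extend that
map to $\bb$. This gives (b).
\end{proof}

Iteration gives the following perturbation result, in which the size of
the predual plays no role.

\begin{cor}\label{perturb}
Let $A\subset M$ be a separable exact $C^*$-subalgebra, let $x\in M$ be a
self-adjoint contraction, and let $\e>0$. There is a self-adjoint
contraction $y\in M$ such that $|x-y|\le\e$ and $C^*(A,y)$ is exact.
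\end{cor}

\begin{proof}
Let $P$ be the unital full free product of $A$ and $C[-1,1]$, and let $X$
be the canonical generator of the second factor. A self-adjoint
contraction $f\in C([0,1],M)$ with $f(0)=0$ defines a $*$-homomorphism
$\rho_f\colon P\to Z(A)$ which is the identity on $A$ and sends $X$ to $f$.

Start with $f_1(s)=sx$. Given $f_n$, write $\rho_n=\rho_{f_n}$ and apply
Proposition~\ref{key} to $C=\rho_n(P)$, with $e_i=0$. By (a) and (d), the
sequences $(\Lambda_i\rho_n)_i$ and $(\rho_{\Lambda_i(f_n)})_i$ induce
$*$-homomorphisms $P\to\ell_\infty(\bb)/c_0(\bb)$ which agree on $A$ and on
$X$. Therefore
\[
\|\Lambda_i\rho_n(z)-\rho_{\Lambda_i(f_n)}(z)\|\to0\qquad(z\in P).
\]
Fix in advance increasing finite sets $W_n\subset P$ whose union spans a
dense $*$-subalgebra. By (b) and (c), we can take $f_{n+1}=\Lambda_i(f_n)$
with $i$ so large that
\[
|f_{n+1}(1)-f_n(1)|<2^{-n}\e,\qquad
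\|T^{(n)}\rho_n(z)-\rho_{n+1}(z)\|<2^{-n}\quad(z\in W_n),
\]
where $T^{(n)}$ is the corresponding factorable map. Note that $f_{n+1}$
is again a self-adjoint contraction vanishing at $0$.

Let $y$ be the strong limit of $f_n(1)$, and let $\pi\colon P\to M$ be the
identity on $A$ and send $X$ to $y$. Then $|x-y|\le\e$, and
$\rho_n(z)(1)\to\pi(z)$ strongly for every $z\in P$. In particular
$\|\pi(z)\|\le\liminf_n\|\rho_n(z)\|$. By Proposition~\ref{limit},
$\pi(P)=C^*(A,y)$ is exact.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(\ref{c1})$\Rightarrow$(\ref{c2}):
Suppose first that $M$ is $\sigma$-finite. Let $\kappa=\omega$ if the
predual is separable, and $\kappa=\omega_1$ otherwise. The ultraweak
topology on the set of self-adjoint contractions has a base of cardinality
at most $\kappa$, so this set has a dense subset of cardinality at most
$\kappa$. List the pairs $(x,1/n)$, with $x$ in that subset and $n\ge1$, as
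$(x_\alpha,\e_\alpha)_{\alpha<\kappa}$. Start with any separable exact
$A_0\subset M$. Put $A_{\alpha+1}=C^*(A_\alpha,y_\alpha)$, where $y_\alpha$
is given by Corollary~\ref{perturb} for $A_\alpha$, $x_\alpha$ and
$\e_\alpha$. At limit ordinals take the norm closure of the union. Every
$\alpha<\kappa$ is countable, so $A_\alpha$ is separable and exact, and the
recursion continues. The algebra $A_\kappa$ is exact and weakly dense. If
$\kappa=\omega$ it is separable, which proves the last assertion of the
theorem.

An arbitrary von Neumann algebra has the form
$M=\prod_\lambda N_\lambda\mathbin{\bar\otimes}\B(\kk_\lambda)$ with
$\sigma$-finite $N_\lambda$ \cite[Part III, Chapter 1]{dixmier}. Each
$N_\lambda$ is isomorphic to a corner $pMp$. Property (L) passes to
corners: compose with the u.c.p.\ maps $x\mapsto x+\nu(x)(1-p)$ and
$x\mapsto pxp$, where $\nu$ is a state of $pMp$. So $N_\lambda$ has a
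weakly dense exact subalgebra $A_\lambda$. Adjoining the unit of $M$ to the
$c_0$-sum of the algebras $A_\lambda\otimes_{\min}\K(\kk_\lambda)$, we obtain a
weakly dense exact subalgebra of $M$.

(\ref{c2})$\Rightarrow$(\ref{c3}):
The inclusion of a weakly dense exact subalgebra $A$ extends to a normal
surjective $*$-homomorphism $\psi\colon A^{**}\to M$. It is an isomorphism
on $pA^{**}$ and vanishes on $(1-p)A^{**}$, for a central projection $p$.
For any normal state $\nu$ of $M$, the map
$x\mapsto(\psi|_{pA^{**}})^{-1}(x)+\nu(x)(1-p)$ is a normal u.c.p.\ right
inverse.

The implication (\ref{c3})$\Rightarrow$(\ref{c4}) is trivial, and
(\ref{c4})$\Rightarrow$(\ref{c1}) is the result of \cite{ozawa} recalled
in the introduction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
By the assumption on the type, we can halve the identity repeatedly. This
gives unital subalgebras $U_1\subset U_2\subset\cdots\subset M$ with
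$U_m\cong\M_{2^m}$. The norm closure $U$ of their union is simple.

\emph{Claim.} Let $D=U_m$ and let $C\subset Z(D)$ be a separable
$C^*$-subalgebra. There are integers $m_i>m$, u.c.p.\ maps
$\Gamma_i\colon Z(D)\to Z(U_{m_i})$ fixing $D$ pointwise, factorable maps
$T_i\colon\bb\to\bb$ and projections $e_i\in U_{m_i}$ such that (a), (b)
and (c) hold for $\Gamma_i$, and
\begin{itemize}
\item[(f)] for $f\in C$, the path $e_i\Gamma_i(f)e_i$ is a constant in
$U_{m_i}$, and its norm tends to $\|f\|$.
\end{itemize}

To see this, write $M=D\otimes N$ and $\bb=D\otimes\bb'$, where
$N=D'\cap M$ and $\bb'$ is the relative commutant of $D$ in $\bb$. The
algebra $N$ is weakly exact, being isomorphic to a corner of $M$. We have
$Z(D)=D\otimes Z'$, where $Z'$ is the unitized cone over $N$. Enlarging
$C$, we may assume that $C=D\otimes C'$ with $C'\subset Z'$ separable.
Take mutually orthogonal nonzero projections
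$e_i\in\bigcup_l(N\cap U_l)$. Proposition~\ref{key}, applied to $N$,
$\C1$, $C'$ and $(e_i)$, gives maps $\Lambda_i$ and $T_i'$.

Since $C'$ is quasidiagonal, there are asymptotically multiplicative and
asymptotically isometric u.c.p.\ maps $\chi_i\colon C'\to\M_{r(i)}$. Adding
copies of the character $f\mapsto f(0)$, we may assume that $r(i)$ is a
power of $2$. Along every subsequence, the $\chi_i$ induce an injective
$*$-homomorphism into $\prod\M_{r(i)}/\bigoplus\M_{r(i)}$. Hence
$\id_D\otimes\chi_i$ is asymptotically isometric too. Extend $\chi_i$ to a
u.c.p.\ map on $\bb'$, and identify $\M_{r(i)}$ with a unital subalgebra
of $e_i(N\cap U_{m_i})e_i$ for a large $m_i$. Put
\begin{align*}
\Gamma_i&=\id_D\otimes\bigl((1-e_i)\Lambda_i(\cdot)(1-e_i)+\chi_i\bigr),\\
T_i&=\id_D\otimes\bigl((1-e_i)T_i'(\cdot)(1-e_i)+\chi_i\bigr).
\end{align*}
The last assertion of Proposition~\ref{key} shows that $\Gamma_i$ maps
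$Z(D)$ into $Z(U_{m_i})$. Property (a) follows from (a) and (e) for
$\Lambda_i$. Property (c) follows from (c) for $\Lambda_i$, since
$e_i\to0$ strongly. Properties (b) and (f) are clear. The claim is proved.

Let $(x_j)$ be a sequence of self-adjoint contractions in $M$, every tail
of which is $|\cdot|$-dense among the self-adjoint contractions. Let $P$
be the unital full free product of $U$ and countably many copies of
$C[-1,1]$, with generators $X_j$. Put $P_n=C^*(U_n,X_1,\ldots,X_n)$.
Choose increasing finite sets $W_n\subset P_n$ containing
$X_1,\ldots,X_n$, whose union is dense in $P$ and closed under products
and adjoints.

We construct matrix algebras $D_n=U_{m(n)}\supset U_n$ and
$*$-homomorphisms $\rho_n\colon P\to Z(U)$ which are the identity on $U$
and satisfy $\rho_n(X_j)\in Z(D_n)$ for all $j$. Put $D_1=U_1$ and
$\rho_1(X_j)(s)=sx_j$. At stage $n$, apply the claim to $D_n$ and
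$\rho_n(P_n)$. For a large $i$, denote $\Gamma_i$, $T_i$, $e_i$, $U_{m_i}$
by $\Phi_n$, $T^{(n)}$, $p_n$, $D_{n+1}$, and put
\[
\rho_{n+1}(X_j)=\begin{cases}
\Phi_n\rho_n(X_j)&\text{if }j\le n,\\
\rho_n(X_j)&\text{if }j>n.\end{cases}
\]
For $z\in P_n$, write $c_n(z)=p_n\Phi_n(\rho_n(z))p_n\in D_{n+1}$. Arguing as in
Corollary~\ref{perturb} and using (f), we choose $i$ so that, for $z\in W_n$,
\begin{align*}
\|\Phi_n\rho_n(z)-\rho_{n+1}(z)\|&<2^{-n},&
\|T^{(n)}\rho_n(z)-\rho_{n+1}(z)\|&<2^{-n},\\
|\rho_{n+1}(z)(1)-\rho_n(z)(1)|&<2^{-n},&
\|\rho_n(z)\|-\|c_n(z)\|&<2^{-n}.
\end{align*}
The strong$^*$ limit $\pi(z)=\lim_n\rho_n(z)(1)$ defines a
$*$-homomorphism $\pi\colon P\to M$ which is the identity on $U$. Its
range is exact by Proposition~\ref{limit}. It is weakly dense because
$|\pi(X_j)-x_j|\le2^{1-j}$.

It remains to show that $\pi(P)$ is simple. For $z\in W_n$ and $l\ge n$, put
$h_l=\Phi_l\cdots\Phi_n\rho_n(z)$. Then
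$\|\rho_{l+1}(z)-h_l\|\le2^{1-n}$ and $\|h_l\|\le\|\rho_n(z)\|$. The maps
$\Phi_{n+1},\Phi_{n+2},\ldots$ fix $D_{n+1}$ pointwise and hence are
$D_{n+1}$-bimodular, so $p_nh_lp_n=c_n(z)$. Evaluating at $1$ and letting
$l\to\infty$, we get
\[
\|\pi(z)\|\le\|c_n(z)\|+3\cdot2^{-n},\qquad
\|p_n\pi(z)p_n-c_n(z)\|\le2^{1-n}.
\]
Let $Q$ be a nonzero quotient map of $\pi(P)$. It is isometric on the
simple unital subalgebra $U$, which contains $c_n(z)$. Thus
\[
\|Q\pi(z)\|\ge\|c_n(z)\|-2^{1-n}\ge\|\pi(z)\|-5\cdot2^{-n}.
\]
Since the sets $W_n$ increase and have dense union, $Q$ is isometric.
\end{proof}

We turn to the counterexample. Let $g_1,g_2$ be the free generators of
$\F_2$. The full group $C^*$-algebra $C^*(\F_2)$ is neither exact
\cite{wassermann} nor locally reflexive \cite{eh}; see also
\cite[Sections 3.7 and 9.1]{bo}. By Choi's theorem \cite{choi}, it embeds in a
countable product of matrix algebras, and hence in the separable
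hyperfinite $\mathrm{II}_1$ factor $R_0$. Let $w_j\in R_0$ be the image of
$g_j$. In $R=\M_2(R_0)$, consider the self-adjoint unitaries
\[
v_1=\begin{pmatrix}0&1\\1&0\end{pmatrix},\qquad
v_{j+1}=\begin{pmatrix}0&w_j^*\\w_j&0\end{pmatrix}\quad(j=1,2).
\]
Then $g_j\mapsto v_1v_{j+1}=\diag(w_j,w_j^*)$ is faithful on $C^*(\F_2)$.
Put
\[
v=\diag(v_1,v_2,v_3)\in\M_3\otimes R,
\]
and let $c\in\M_3\otimes1$ be the cyclic permutation matrix with
$cvc^*=\diag(v_2,v_3,v_1)$.

\begin{lem}\label{obstruction}
Let $S$ be an exact operator system and let $\Psi\colon S\to\M_3\otimes R$
be u.c.p. The norm closure of the image of the unit ball of $S$ cannot
contain both $c$ and $v$.
\end{lem}

\begin{proof}
Suppose that it does. Represent $\M_3\otimes R$ faithfully on $\kk$, and
define $\pi\colon C^*(\F_2)\to\B(\kk)$ by $\pi(g_1)=c$ and $\pi(g_2)=v$.
Given $n$, choose contractions $s_1,s_2\in S$ with
$\|\Psi(s_j)-\pi(g_j)\|<1/n$. Let $E$ be the span of $1,s_1,s_2$, and
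choose an injective c.c.\ map $\alpha\colon E\to\M_{r(n)}$ whose inverse
has c.b.\ norm at most $1+1/n$. The unital linear map $g_j\mapsto s_j$ on
the span of $1,g_1,g_2$ is c.c., as one sees by dilating the $s_j$ to
unitaries. By Wittstock's theorem, its composition with $\alpha$ extends to
a c.c.\ map $\alpha_n\colon C^*(\F_2)\to\M_{r(n)}$, and
$(1+1/n)^{-1}\Psi\alpha^{-1}$ extends to a c.c.\ map
$\beta_n\colon\M_{r(n)}\to\B(\kk)$.

The sequence $(\beta_n\alpha_n)$ induces a map from $C^*(\F_2)$ to
$\ell_\infty(\B(\kk))/c_0(\B(\kk))$ which is unital and c.c., hence u.c.p.
It sends $g_j$ to the unitary $\pi(g_j)$, so both generators lie in its
multiplicative domain. Therefore $\beta_n\alpha_n\to\pi$ in the point-norm
topology.

Let $\iota$ be the endomorphism of $C^*(\F_2)$ with
$\iota(g_j)=g_2g_1^jg_2g_1^{-j}$. Then $\pi\iota(g_j)$ is a diagonal matrix
with first entry $v_1v_{j+1}$, so $\pi\iota$ is faithful. On each finite
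dimensional subspace of $C^*(\F_2)$, the maps $\beta_n\alpha_n\iota$
converge in c.b.\ norm to the complete isometry $\pi\iota$. So the maps
$\alpha_n\iota$ embed that subspace into matrix algebras with c.b.\
distortion tending to $1$. This makes $C^*(\F_2)$ exact, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{example}]
Let $I$ and $J$ be sets of cardinalities $\aleph_2$ and $\aleph_1$. For
$\alpha\in I$ and $\xi\in J$, let $Q_\alpha$ be a copy of $\M_3$ and
$R_{\alpha\xi}$ a copy of $R$. Form the tracial tensor products
\[
N_\alpha=Q_\alpha\otimes\overline{\bigotimes_{\xi\in J}}R_{\alpha\xi},
\qquad N=\overline{\bigotimes_{\alpha\in I}}N_\alpha.
\]
Let $v_{\alpha\xi}\in Q_\alpha\otimes R_{\alpha\xi}$ be the copy of $v$.
These self-adjoint unitaries commute with each other, because $v$ is
diagonal. Hence the automorphisms
$\sigma_\xi=\bigotimes_\alpha\Ad v_{\alpha\xi}$ define a trace preserving
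action of $G=\bigoplus_J\Z/2\Z$ on $N$. We put
\[
M=N\rtimes G.
\]
We write $u_g$ for the canonical unitaries and identify $\xi\in J$ with the
corresponding generator of $G$. A nontrivial element of $G$ acts
nontrivially on every $N_\alpha$, whereas a unitary of $N$ commutes with all
but countably many of them. So the action is outer and $M$ is a
$\mathrm{II}_1$ factor.

For $I'\subset I$ and $J'\subset J$, let $N(I',J')$ be the von Neumann
algebra generated by the $Q_\alpha$ and $R_{\alpha\xi}$ with
$\alpha\in I'$ and $\xi\in J'$, and put
\[
M(I',J')=N(I',J')\rtimes\bigoplus_{J'}\Z/2\Z\subset M.
\]
If $I'$ and $J'$ are finite, the action here is implemented by the
commuting self-adjoint unitaries $\prod_{\alpha\in I'}v_{\alpha\xi}$ of
$N(I',J')$. Then $M(I',J')$ is a finite direct sum of copies of the
hyperfinite algebra $N(I',J')$. The directed union of these algebras is
dense, so $M$ is hyperfinite and its predual has density character at most
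$\aleph_2$. It also follows that each element of $M$ lies in some
$M(I',J')$ with $I'$ and $J'$ countable.

Now let $S$ be any operator system with a u.c.p.\ map $\psi\colon S\to M$
which sends the unit ball of $S$ onto a $\|\cdot\|_2$-dense subset of the
unit ball of $M$. For each $\alpha\in I$, choose a countable set
$X_\alpha$ of contractions in $S$ such that the $\|\cdot\|_2$-closure of
$\psi(X_\alpha)$ contains the unitary group of $Q_\alpha$. For each
$\xi\in J$, choose a countable set $Y_\xi$ of contractions in $S$ such that
the $\|\cdot\|_2$-closure of $\psi(Y_\xi)$ contains $u_\xi$. The union of
all the $\psi(Y_\xi)$ lies in $M(I',J)$ for a set $I'$ of cardinality at
most $\aleph_1$. Fix $\alpha\notin I'$. Then
$\psi(X_\alpha)\subset M(I,J')$ for a countable $J'$. Fix $\xi\notin J'$.
For this pair we have
\[
\psi(X_\alpha)\subset M(I,J\setminus\{\xi\}),\qquad
\psi(Y_\xi)\subset M(I\setminus\{\alpha\},J).
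\]

Let $E\colon M\to M(\{\alpha\},\{\xi\})$ and
$E_0\colon N\to Q_\alpha\otimes R_{\alpha\xi}$ be the trace preserving
conditional expectations. For $x\in N$, the element $E(xu_g)$ is
$E_0(x)u_g$ if $g\in\{0,\xi\}$, and is zero otherwise. Consequently
\[
E\psi(X_\alpha)\subset Q_\alpha,\qquad
E\psi(Y_\xi)\subset\C1+\C u_\xi.
\]
Both spaces are finite dimensional, so approximation in $\|\cdot\|_2$ is
approximation in norm there. Let
\[
\chi\colon M(\{\alpha\},\{\xi\})\to
Q_\alpha\otimes R_{\alpha\xi}=\M_3\otimes R,\qquad
\chi(x+yu_\xi)=x+yv,
\]
which is a $*$-homomorphism, and put $\Psi=\chi E\psi$. We conclude that
the norm closure of $\Psi(X_\alpha\cup Y_\xi)$ contains $v$ and all
unitaries of $\M_3\otimes1$. By Lemma~\ref{obstruction}, $S$ is not exact.

If (\ref{c4}) held, the map $S^{**}\to M$ would send the unit ball onto
the unit ball. By Goldstine's theorem the image of the unit ball of $S$
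would be ultraweakly dense in that of $M$, and by convexity it would be
$\|\cdot\|_2$-dense. We have just excluded this. So (\ref{c4}) fails. So do
(\ref{c2}) and (\ref{c3}), since the proofs of
(\ref{c2})$\Rightarrow$(\ref{c3})$\Rightarrow$(\ref{c4}) make no use of the
size of the predual. By Theorem~\ref{main}, the density character of the
predual is exactly $\aleph_2$.

Finally, suppose that $S\subset M$ is a weakly dense locally reflexive
$C^*$-subalgebra. Local reflexivity means that the inclusion of each finite
dimensional operator system in $S^{**}$ is a point-weak$^*$ limit of
c.c.p.\ maps into $S$, and it passes to subalgebras
\cite{eh}\cite[Chapter 9]{bo}. By Kaplansky's theorem, the above
construction applies with $\psi$ the inclusion. Put
$A=C^*(1,X_\alpha,Y_\xi)\subset S$ and
\[
L=R_{\alpha\xi}'\cap M,\qquad V=C^*(v_1,v_2,v_3)\subset R_{\alpha\xi},
\qquad C=\M_3\otimes V.
\]
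We have $M(I,J\setminus\{\xi\})\subset L$ and
$M(I\setminus\{\alpha\},J)\subset L+Lu_\xi$. Moreover
$u_\xi v_{\alpha\xi}\in L$ and $v_{\alpha\xi}\in Q_\alpha\otimes V$, with
$Q_\alpha\subset L$. Thus $A$ lies in the closed linear span of $LV$. The
map $\chi E$ is $R_{\alpha\xi}$-bimodular, so it sends $L$ into
$\M_3\otimes1$. Hence $\Psi(A)\subset C$.

Consider the normal u.c.p.\ map $(\Psi|_A)^{**}\colon A^{**}\to C^{**}$. By
weak$^*$ compactness, $v$ and the unitaries of $\M_3\otimes1$ are images of
contractions in $A^{**}$. Such contractions lie in the multiplicative
domain, and their images generate $C$. The multiplicative domain is
therefore a von Neumann algebra which is mapped homomorphically onto
$C^{**}$. So $(\Psi|_A)^{**}$ has a right inverse $j$ which is a possibly
non-unital $*$-homomorphism. On a finite dimensional operator system in
$C^{**}$, approximate $j$ by c.c.p.\ maps into $A$ and compose these with
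$\Psi$. This shows that $C$ is locally reflexive. But $C$ contains
$C^*(\F_2)$, a contradiction.
\end{proof}

\end{document}
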